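\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newenvironment{proof}{\par\noindent{\bf Proof:}\ }{\hfill\rule{2mm}{2mm}\par\medskip}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\R}{\mathcal R}
\newcommand{\Sl}{\mathcal S}
\newcommand{\T}{\mathcal T}
\newcommand{\CC}{\mathbb C}
\newcommand{\one}{\mathbf 1}
\newcommand{\NP}{\mathsf{NP}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Prob}{Prob}

\begin{document}

\title{\bf Reducible Inclusions and\\ Commuting Local Hamiltonians:\\
From Depth 2 to Classical Certificates\\ in Two Dimensions}
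\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the commuting local Hamiltonian problem on the two-dimensional
square lattice is in $\NP$ for every fixed local dimension $d$. This was known
for $d\le3$, and for larger $d$ only under restrictions on the terms.

The interaction algebras of two nested boundary arcs form a reducible inclusion
$\N\subset\M$. The operators which cross the ends of the arc lie in a space
$\A\M$, where $\A$ has bounded dimension and commutes with $\N$. This is the
form in which Nill, Szlach\'anyi and Wiesbrock obtain depth 2 for weak Hopf
crossed products. We show that compression by a suitable minimal projection
$p\in\M$ reduces $\A\M$ to a space whose dimension is controlled by an index of
$\N\subset\M$ at $p$, and that this index is typically bounded when the ends of
the arc are random. The Lov\'asz local lemma makes it bounded on all arcs of a
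Whitney decomposition at once. A nonzero partial trace of the ground state
projection then becomes a matrix product operator of polynomial bond dimension,
which can be certified recursively. On an $L\times L$ lattice the verification
takes time $L^{O(\log d)}$.
\end{abstract}

\newpage
{\footnotesize\tableofcontents}

\section{Introduction}

\subsection{Motivation}

Bravyi and Vyalyi [BV] asked how hard it is to determine the ground state
energy of a local Hamiltonian whose terms commute. The problem contains
classical constraint satisfaction, so the question is whether it lies in $\NP$.
They proved that it does for two-body terms, and Aharonov and Eldar [AE] did
the same for three-body terms on qubits.

The most studied case is the square lattice, with a $d$-dimensional particle on
each site and one term on each plaquette. Schuch [Sch] proved membership in
$\NP$ for $d=2$, and Aharonov, Kenneth and Vigdorovich [AKV] made this
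constructive. Irani and Jiang [IJ] treated $d=3$, as well as terms which are
tensor products of one-site operators. Bostanci and Hwang [BH] treated terms of
rank one. Hastings [Ha] dealt with several special classes for arbitrary $d$
and gave part of an argument for the general case. For unrestricted terms and
$d\ge4$ the question has remained open; see [IJ] and the recent account in
[SZ]. Since grouping sites increases $d$, only a result for all $d$ covers
general finite range interactions.

In this paper we answer the question for all $d$. Two examples show what a
certificate has to cope with.

\bigskip\noindent{\em 1. Classical constraints:}

\smallskip
If all terms are diagonal in a product basis, a satisfying configuration is a
certificate. The constraint which a large region imposes on its boundary may
nevertheless be very complicated. It becomes simple only after the variables
inside the region have been fixed.

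\bigskip\noindent{\em 2. The toric code:}

\smallskip
In Kitaev's model [Ki], and in the models of Levin and Wen [LW], there are no
classical variables to fix, and the ground states are not produced by circuits
of bounded depth. Here the constraint on the boundary is simple from the start,
but it is nonlocal: it says that no net charge is enclosed.

\bigskip
A general instance may mix both kinds of behaviour, in bases and on length
scales which vary from place to place. We therefore need a way of ``fixing the
variables'' which does not depend on classifying the terms.

Our method has a parallel in the work of Nill, Szlach\'anyi and Wiesbrock [NSW] on
reducible inclusions. For an action of a finite dimensional weak Hopf algebra
$\A$ on $\M$, with fixed points $\N$, the next algebra of the Jones tower
satisfies
\begin{equation}\label{depth2}
\M_1=\A\M,\qquad [\A,\N]=0
\end{equation}
[NSW, Sections 3.1 and 4.1]. Here and below a product of subspaces means the
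linear span of products. Depth 2 is proved there by finding a quasi-basis of
$\M_1$ over $\M$ in the commutant of $\N$, and neither the centres nor the
relative commutant $\N'\cap\M$ need be trivial.

We meet the relations \eqref{depth2} on the boundary of a region. The algebra
$\M$ is the interaction algebra of an arc, $\N$ is that of the same arc without
its end sites, and $\A$ is the matrix algebra of the two end sites. Everything
the region does to the arc lies in $\A\M$. In our case $\A\M$ is only a linear
space and there is no coproduct, so \eqref{depth2} is all that the two settings share. It
suffices because a minimal projection of $\N$ can be moved through $\A$. Such
projections will play the part of the values of classical variables.

Several other ingredients have a history. The use of commuting interaction
algebras for this problem is due to [BV]. Certifying a trace with inserted
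projections, in place of a state, is due to [Sch]. The plan of propagating
boundary operators in matrix product form, with insertions that keep the bond
dimension small, is that of [Ha]. We also use Whitney's decomposition [Wh], the
lopsided local lemma of Erd\H{o}s and Spencer [ES], and the fact, familiar from
[MS,V2], that a tensor network with logarithmic cuts can be contracted in
polynomial time.

\subsection{The basic setting}

Let $d\ge2$ and $L=2^m$ with $m\ge1$. The {\em sites} are the points of
$\Lambda=\{0,\dots,L\}^2$, and $n=|\Lambda|$. A {\em bond} is a unit segment
joining two sites and a {\em plaquette} $\Box$ is a unit square. A subset of
the plane will also stand for the set of sites in it. For $X\subset\Lambda$ let
$\B(X)$ be the algebra of operators on $(\CC^d)^{\otimes X}$, regarded as a
subalgebra of $\B(\Lambda)$. We write $\tr_X$ for the unnormalized partial
trace, $\|\cdot\|_2$ for the Hilbert--Schmidt norm of $\B(X)$, and
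$[r]=\{1,\dots,r\}$.

\begin{definition}\rm
({\em Commuting plaquette systems})\\
A commuting plaquette system is a family of pairwise commuting orthogonal
projections $P_\Box\in\B(\Box)$, one for each plaquette. It is
{\em satisfiable} if $P:=\prod_\Box P_\Box\neq0$.
\end{definition}
Thus the system is satisfiable iff $\sum_\Box(\one-P_\Box)$ has ground state
energy zero. Our verifier reads only $O(mn^2\log d)$ binary digits of each
matrix element of the $P_\Box$. Any encoding from which $t$ digits can be
computed in time polynomial in $t$ and the input length will therefore do.

\begin{definition}\rm
({\em Slices})\\
For $T\in\B(X)$ and $Y\subset X$ put
$$
\Sl_Y(T):=\{\tr_{X\setminus Y}(xT)\mid x\in\B(X\setminus Y)\}\subset\B(Y),
\qquad \rk_Y(T):=\dim\Sl_Y(T).
$$
\end{definition}
The space $\Sl_Y(T)$ is the smallest subspace $\Sl$ with
$T\in\Sl\otimes\B(X\setminus Y)$, and $\rk_Y(T)=\rk_{X\setminus Y}(T)$ is the
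operator Schmidt rank. The following properties are immediate.
\begin{itemize}
\item[(S1)] If $X$ is the disjoint union of sets $Y_j$, then
$T\in\bigotimes_j\Sl_{Y_j}(T)$.
\item[(S2)] An operator which commutes with $T$ and acts trivially on
$X\setminus Y$ commutes with $\Sl_Y(T)$.
\item[(S3)] If $y\in\Sl_Y(T)$ and $Z\subset Y$, then $\Sl_Z(y)\subset\Sl_Z(T)$.
\item[(S4)] $\Sl_Y(T_1T_2)\subset\Sl_Y(T_1)\Sl_Y(T_2)$ and
$\Sl_Y(T^*)=\Sl_Y(T)^*$.
\end{itemize}

A {\em dyadic square} is a closed square in $[0,L]^2$ whose side $s\ge1$ is a
power of two and whose corners lie in $s\mathbb Z^2$. For such a square $Q$ let
$\partial Q$ be its boundary, $Q^\circ$ its interior and
$P_Q:=\prod_{\Box\subset Q}P_\Box\in\B(Q)$. An {\em arc} is a proper subset of
consecutive sites of the cycle $\partial Q$.

\begin{definition}\rm
({\em Boundary operators})\\
The boundary operators of $Q$ are the elements of
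$\Sl(Q):=\Sl_{\partial Q}(P_Q)$.
\end{definition}
For a plaquette we have $\Sl(\Box)=\CC P_\Box$, and
\begin{equation}\label{sat}
P\neq0\iff\Sl(\Lambda)\neq0 .
\end{equation}

Finally, an operator $T$ on $r$ linearly ordered sites is a {\em matrix product
operator} (MPO) of bond dimension $D$ if in the product basis
$$
\langle s_1\dots s_r|T|t_1\dots t_r\rangle=A_1^{s_1t_1}\cdots A_r^{s_rt_r},
$$
where the matrices have size at most $D\times D$, the first being a row and the
last a column. Such an operator has rank at most $D^2$ across every interval.
Conversely, if $\rk_Y(T)\le D$ for every initial interval $Y$, successive
singular value decompositions [V1] write $T$ as an MPO of bond dimension $D$.
If $\|T\|_2\le1$, all entries of the resulting matrices have modulus at most
one.

\subsection{Summary of results}

The main result is Theorem \ref{main}: {\em satisfiability of commuting
plaquette systems has classical certificates which can be checked in time
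$L^{O(\log d)}$. In particular the problem is in $\NP$ for every fixed $d$.}
No translation invariance or further condition on the terms is assumed.

Section 2 concerns inclusions $\N\subset\M$ of finite dimensional
$C^*$-algebras. In Section 2.1 we attach an index $\ind(p)$ to suitable minimal
projections $p\in\M$ and deduce from \eqref{depth2} that
$$
\dim(p\,\A\M\,p)\le\dim\A\cdot\ind(p).
$$
The index may be exponentially large. In Section 2.2 we show that in a long
increasing family of algebras it is bounded with high probability, whatever
state is used to select $p$.

Section 3 sets up the geometry. In Section 3.1 a square is divided into faces
which shrink towards its boundary, and the boundaries of the faces are cut into
arcs. In Section 3.2 we verify \eqref{depth2} for the algebras of these arcs.
In Section 3.3 we write the gluing of boundary operators as a tensor network
with cuts of logarithmic size.

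In Section 4.1 we choose the arcs and the projections so that all indices are
bounded simultaneously. In Section 4.2 this yields a nonzero element of
$\Sl(\Lambda)$ which is assembled from MPOs of polynomial bond dimension.

The projections themselves need not have a short description. In Section 5.1 we
replace them by sparse operators with the same effect and obtain the
certificate. Section 5.2 contains the main theorem and its consequences for
finite range Hamiltonians and for higher dimensions. Rounding errors are
treated in the Appendix.

\section{Reducible Inclusions}

In this section all algebras are finite dimensional $C^*$-algebras and all
inclusions are unital. Centres and relative commutants are arbitrary. If $p$ is
a minimal projection of $\M$, then $\M p$ is the simple $\M$-module on which
$p$ does not vanish.

\subsection{Compressing a depth 2 extension}

\begin{definition}\rm
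({\em Adapted projections})\\
Let $\N\subset\M$. A minimal projection $p\in\M$ is {\em adapted} if $p\le q$
for some minimal projection $q\in\N$. Its {\em index} is
$$
\ind(p):=\dim\M p\,/\,\dim\N q .
$$
An {\em adapted resolution} is a set of mutually orthogonal adapted projections
with sum $\one$.
\end{definition}
The projection $q$ is unique, since the meet of two candidates is a nonzero
projection of $\N$. To obtain an adapted resolution, decompose $\one$ into
minimal projections of $\N$ and decompose each of these in $\M$.

\begin{proposition}\label{compress}
{\rm (Depth 2 compression)}\\
Let $\N\subset\M\subset\B$, let $\A\subset\N'\cap\B$ be a subspace and let
$p\in\M$ be adapted. Then $\ind(p)\ge1$ and
$$
\dim(p\,\A\M\,p)\le\dim\A\cdot\ind(p).
$$
\end{proposition}
\begin{proof}
The multiplicity of the simple module $\N q$ in the $\N$-module $\M p$ is
$\dim{\rm Hom}_\N(\N q,\M p)=\dim q\M p$. Since $p\in q\M p$, we get
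$1\le\dim q\M p\le\ind(p)$. For $a\in\A$ and $x\in\M$ we have
$$
paxp=pqaxp=(pa)(qxp).
$$
Hence $p\A\M p\subset(p\A)(q\M p)$, which gives the bound.
\end{proof}

If $\M$ is abelian, every index equals one. In general, adding local generators
may produce a very large index. Let $\N$ be generated by the swaps of
neighbouring sites in a chain of length $r$, and obtain $\M$ by adding the
operators on the last site. Then $\M$ is the full matrix algebra. The
projection $q$ onto the symmetric tensors has $\dim\N q=1$, so $\ind(p)=d^r$
for every minimal $p\le q$.

\subsection{The typical index}

Jumps of this size are rare, because the dimension of a simple module can only
increase along a tower and is bounded by that of the Hilbert space. Let
$z_\lambda$ be the minimal central projections of $\M$, with
$z_\lambda\M\cong M_{n_\lambda}(\CC)$, and put
$$
\Theta_\M:=\sum_\lambda(\log_dn_\lambda)\,z_\lambda .
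$$
If $\M\subset\B(X)$, then $0\le\Theta_\M\le|X|$. For adapted $p\le q$ we have
$\Theta_\M p=\log_d(\dim\M p)\,p$ and
$\Theta_\N p=\Theta_\N qp=\log_d(\dim\N q)\,p$. Hence every adapted resolution
$\R$ satisfies
\begin{equation}\label{theta}
\Theta_\M-\Theta_\N=\sum_{p\in\R}\log_d\ind(p)\;p\ \ge\ 0 .
\end{equation}

\begin{proposition}\label{typical}
{\rm (Large indices are rare)}\\
Let $u,w\ge1$, and let $\M_{ij}\subset\B(X)$, $0\le i\le u$, $0\le j\le w$, be
algebras which increase with $i$ and with $j$. For $i,j\ge1$ let $\R_{ij}$ be
an adapted resolution for $\M_{i-1,j-1}\subset\M_{ij}$. Then for every state
$\sigma$ and every $t>0$
$$
\frac1{uw}\sum_{i=1}^u\sum_{j=1}^w\ \sum_{p\in\R_{ij},\ \ind(p)>d^t}\sigma(p)
\ \le\ \frac{|X|}t\Big(\frac1u+\frac1w\Big).
$$
\end{proposition}
\begin{proof}
Put $h_{ij}:=\sigma(\Theta_{\M_{ij}})\in[0,|X|]$. All terms in \eqref{theta}
are positive, so the innermost sum is at most $(h_{ij}-h_{i-1,j-1})/t$. Write
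$$
h_{ij}-h_{i-1,j-1}=(h_{ij}-h_{i-1,j})+(h_{i-1,j}-h_{i-1,j-1}).
$$
The first bracket telescopes in $i$ and the second in $j$. The sum over $i$ and
$j$ is therefore at most $(w+u)|X|$.
\end{proof}

\section{Boundary Operators}

From now on a commuting plaquette system is fixed. In this section $Q$ is a
dyadic square of side $2^k$ with $k\ge1$. We describe how boundary operators of
$Q$ are obtained from those of smaller squares.

\subsection{Faces, stars and arcs}

Let $\delta(z)$ be the distance from $z\in Q$ to $\partial Q$. Tile the layer
$\{\delta\le1\}$ by plaquettes. For each power of two $s$ with
$1\le s\le2^{k-2}$, tile the layer $\{s\le\delta\le2s\}$ by dyadic squares of
side $s$. The tiles of these $k$ layers are the {\em faces} of $Q$. We fix an
order on the faces, and products over faces are taken in this order.

The {\em vertices} are the corners of the faces. The {\em skeleton} $\Gamma$ is
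the union of the boundaries of the faces, and the vertices divide it into
{\em edges}. Put $\Gamma^\circ:=\Gamma\setminus\partial Q$, so that $Q^\circ$
is the disjoint union of $\Gamma^\circ$ and the sets $F^\circ$.

The sides of two faces which meet differ by a factor of at most two. Hence an
edge of a face of side $s$ has length $s$ or $s/2$, and a face contains at most
eight vertices. A site lies in at most four faces and an edge in at most two.
Every site of $\partial Q$ is a vertex, and all edges at such a vertex have
length one.

\begin{definition}\rm
({\em Cuts, stars and flags})\\
A {\em cut} $b=(b_e)$ selects one bond $b_e$ in every edge $e$. If $e$ has
length $\ell\ge16$, we require $b_e$ to be one of the middle $\ell/2$ bonds.
After deleting the interiors of these bonds, each component of $\Gamma$
contains exactly one vertex $v$. The set of its sites is the {\em star}
$\Gamma_v$. A {\em flag} is a pair $(F,v)$ of a face and a vertex
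$v\in\partial F$, and its arc is $I_{Fv}:=\Gamma_v\cap\partial F$. A face, and
each of its flags, is {\em large} if the face has side at least 32.
\end{definition}
The arcs $I_{Fv}$ partition $\partial F$. For $v\in\partial Q$ we have
$\Gamma_v=\{v\}$, and the other stars partition $\Gamma^\circ$. Large faces do
not meet $\partial Q$. The arc of a flag which is not large has at most 31
sites.

\begin{lemma}\label{glue}
{\rm (Gluing)}\\
For each face let $T_F=\tr_{F^\circ}(x_FP_F)$ with $x_F\in\B(F^\circ)$, and let
$x\in\B(\Gamma^\circ)$. Then
$$
\tr_{\Gamma^\circ}\Big(x\prod_FT_F\Big)
=\tr_{Q^\circ}\Big(x\prod_Fx_F\cdot P_Q\Big)\ \in\ \Sl(Q).
$$
\end{lemma}
\begin{proof}
For $G\ne F$ the operators $x$, $x_G$ and $P_G$ act trivially on $F^\circ$. So
all partial traces may be moved to the front, and
$\prod_F(x_FP_F)=\prod_Fx_F\cdot P_Q$.
\end{proof}

\subsection{The arc algebras}

For a face $F$ and $J\subset\partial F$, let $\M_F(J)\subset\B(J)$ be the
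unital algebra generated by the spaces
$$
\Sl_{\partial F}(P_\Box),\qquad \Box\subset F,\quad\Box\cap\partial F\subset J ,
$$
where $P_\Box$ is regarded as an element of $\B(F)$. It increases with $J$. Put
$\M_F:=\M_F(\partial F)$. By (S4) these are $*$-algebras, and
$\Sl(F)\subset\M_F$.

\begin{lemma}\label{commute}
The algebras $\M_F$ and $\M_G$ of distinct faces commute.
\end{lemma}
\begin{proof}
Let $\Box\subset F$ and $\Box'\subset G$. The projection $P_{\Box'}$ commutes
with $P_\Box$ and acts trivially on $F^\circ$. By (S2) it commutes with every
$a\in\Sl_{\partial F}(P_\Box)$. Since $a$ acts trivially on $G^\circ$, a second
application of (S2) shows that $a$ commutes with $\Sl_{\partial G}(P_{\Box'})$.
\end{proof}

For an arc $J$ let $J^-$ be the arc obtained by removing its two end sites.

\begin{proposition}\label{arcs}
{\rm (The depth 2 relations for an arc)}\\
Let $J$ be the arc of a large flag $(F,v)$ for some cut. Put
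$$
\N:=\M_F(J^-),\qquad\M:=\M_F(J),\qquad\A:=\B(J\setminus J^-).
$$
Then $\dim\A=d^4$, $[\A,\N]=0$, and $\Sl_J(T)\subset\A\M$ for all
$T\in\Sl(F)$. Consequently every adapted $p\in\M$ satisfies
\begin{equation}\label{small}
\dim\big(p\,\Sl_J(T)\,p\big)\le d^4\,\ind(p).
\end{equation}
\end{proposition}
\begin{proof}
The algebras $\A$ and $\N$ act on disjoint sets of sites. Write $P_F=P_1P_2$,
where $P_2$ is the product of the $P_\Box$ with $\Box\subset F$ and
$\Box\cap\partial F\subset J$, and $P_1$ is the product of the remaining ones.

A plaquette of $F$ which meets $\partial F$ does so either in two neighbouring
sites, or in a corner of $F$ and its two neighbours. If it contributes to $P_1$
and meets $J$, it contains an end site of $J$. The end sites of $J$ are at
distance at least four from the corners of $F$. So the plaquette is of the
first kind and meets $J$ only in that end site. Thus $P_1$ acts trivially on
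$J^-$, and (S4) gives
$$
T\in\Sl_{\partial F}(P_1)\,\Sl_{\partial F}(P_2)
\subset\B(\partial F\setminus J^-)\,\M
=\B(\partial F\setminus J)\otimes\A\M .
$$
Hence $\Sl_J(T)\subset\A\M$, and \eqref{small} follows from Proposition
\ref{compress}.
\end{proof}

For classical constraints the algebra $\M$ is abelian, and choosing $p$ fixes
all that the adjacent constraints can see of the variables in $J$. For the
toric code, with one Pauli stabilizer on each plaquette, $\M$ arises from $\N$
by adding two Pauli operators, so that $\ind(p)\le4$.

\subsection{Networks}

We fix the numbers
\begin{equation}\label{constants}
\chi:=d^{244},\qquad W:=\chi^{144m},\qquad D:=W^2 .
\end{equation}
Note that $D=d^{O(m)}=L^{O(\log d)}$. No attempt is made to optimize the
constants.

\begin{definition}\rm
({\em Networks})\\
A network on $Q$ consists of
\begin{itemize}
\item[a)] a cut,
\item[b)] operators $y_{Fv}(1),\dots,y_{Fv}(D)\in\B(I_{Fv})$ for every flag,
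\item[c)] for every face $F$, an array of complex numbers $c_F(\beta)$ with one
index $\beta_{Fv}\in[D]$ for each vertex $v\in\partial F$,
\item[d)] an operator $\xi_v\in\B(\Gamma_v)$ for every vertex
$v\notin\partial Q$.
\end{itemize}
With these data we put $\xi:=\bigotimes_v\xi_v\in\B(\Gamma^\circ)$ and
\begin{align}
U_F&:=\sum_\beta c_F(\beta)\bigotimes_{v\in\partial F}y_{Fv}(\beta_{Fv})
\ \in\B(\partial F),\label{U}\\
K_v(\beta)&:=\begin{cases}
\tr_{\Gamma_v}\big(\xi_v\prod_{F\ni v}y_{Fv}(\beta_{Fv})\big)\in\CC,
&v\notin\partial Q,\\
\prod_{F\ni v}y_{Fv}(\beta_{Fv})\in\B(\{v\}),&v\in\partial Q,
\end{cases}\label{K}\\
V_Q&:=\sum_{\beta\in[\chi]^{\rm flags}}\ \prod_Fc_F(\beta)\prod_vK_v(\beta)
\ \in\B(\partial Q).\label{V}
\end{align}
Each factor in \eqref{V} depends only on the indices of its own flags. The
network is {\em thin} if $K_v(\beta)=0$ whenever one of the indices
$\beta_{Fv}$, $F\ni v$, exceeds $\chi$.
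\end{definition}

\begin{proposition}\label{net}
{\rm (Contracting a network)}\\
i) If the network is thin, then $V_Q=\tr_{\Gamma^\circ}(\xi\prod_FU_F)$.\\
ii) For every network, $V_Q$ is an MPO of bond dimension $W$ on the sites of
$\partial Q$ in cyclic order. Its matrices can be computed from the arrays
$c_F$ and $K_v$ in $D^{O(1)}$ arithmetic operations. In particular
$\rk_J(V_Q)\le D$ for every arc $J\subset\partial Q$.
\end{proposition}
\begin{proof}
i) Insert \eqref{U} and collect the factors in each star. Since distinct stars
are disjoint, every network satisfies
\begin{equation}\label{full}
\tr_{\Gamma^\circ}\Big(\xi\prod_FU_F\Big)
=\sum_{\beta\in[D]^{\rm flags}}\ \prod_Fc_F(\beta)\prod_vK_v(\beta).
\end{equation}
For a thin network only the terms of \eqref{V} survive.

ii) Consider the graph whose nodes are the vertices and the centres of the
faces, with one link for each flag $(F,v)$. Draw the link as the straight
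segment in $F$ from its centre to $v$. Order the nodes by their polar angle in
$[0,2\pi)$ around the centre $o$ of $Q$, giving $o$ the angle $0$ and breaking
ties in a fixed way. The sites of $\partial Q$ then occur in cyclic order.

Take an initial segment of this order, with last angle $\varphi$, and a link
joining it to its complement. If the link avoids the closed ray of angle $0$,
the angle is continuous along the link and takes the value $\varphi$. So the
link lies in a face which meets one of two rays from $o$. Now
$\delta(z)=2^{k-1}-|z-o|_\infty$. A ray therefore crosses a layer with tiles of
side $s$ in a segment of length $s$ in the maximum norm, and it meets at most
nine tiles of that layer. Hence at most $2\cdot9k\cdot8\le144m$ links leave any
initial segment.

Associate with the $j$-th node a matrix whose rows are the labellings by
$[\chi]$ of the links leaving the first $j-1$ nodes, and whose columns are the
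labellings of the links leaving the first $j$ nodes. An entry is zero unless
the two labellings agree on their common links. Otherwise it is the value of
$c_F$ or $K_v$ on the links at that node. These matrices have size at most
$W\times W$ and their product is $V_Q$. Absorbing the scalar matrices into
those of the sites of $\partial Q$ gives the MPO. Finally, an arc or its
complement is an interval of the linear order, so $\rk_J(V_Q)\le W^2=D$.
\end{proof}

\section{Pinnings}

We now produce thin networks. In Section 4.1 we select adapted projections of
bounded index for all large flags of one square. In Section 4.2 we do this on
all scales and use the projections as the operators $\xi_v$.

\subsection{Tame pinnings}

Let $Q$ be as in Section 3. For every large face $F$ and every arc $J$ which
occurs for one of its flags, fix an adapted resolution $\R_F(J)$ for
$\M_F(J^-)\subset\M_F(J)$.

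\begin{definition}\rm
({\em Pinnings})\\
A pinning of $Q$ consists of a cut and a projection
$p_\alpha\in\R_F(I_{Fv})$ for every large flag $\alpha=(F,v)$. It is {\em tame}
if $\ind(p_\alpha)\le d^{240}$ for all $\alpha$.
\end{definition}
The $p_\alpha$ commute. For flags of distinct faces this is Lemma
\ref{commute}, and distinct flags of the same face have disjoint arcs. So
$x:=\prod_\alpha p_\alpha$ is a projection in $\B(\Gamma^\circ)$, equal to
$\one$ if there are no large flags. For a fixed cut the projections $x$ of the
various pinnings are mutually orthogonal and have sum $\one$.

\begin{theorem}\label{tame}
{\rm (Existence of tame pinnings)}\\
For every state $\rho$ on $\B(\Lambda)$ there is a tame pinning of $Q$ with
$$
\rho(x)\ge(2d)^{-|\Gamma^\circ|}.
$$
\end{theorem}
The proof uses the following form of the local lemma. We include the short
standard argument.

\begin{lemma}\label{lll}
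{\rm [ES]}
Let $E_\alpha$ be events indexed by the $N$ nodes of a graph of maximal degree
at most $\Delta$, and let $0<\theta<1$. Write $G_Y$ for the event that no
$E_\gamma$ with $\gamma\in Y$ occurs. Suppose that
$$
\Prob(E_\alpha\cap G_Y)\le\theta(1-\theta)^\Delta\,\Prob(G_Y)
$$
whenever $Y$ contains neither $\alpha$ nor a neighbour of $\alpha$. Then with
probability at least $(1-\theta)^N$ none of the events occurs.
\end{lemma}
\begin{proof}
It suffices to show $\Prob(E_\alpha\cap G_Y)\le\theta\Prob(G_Y)$ for all $Y$
and all $\alpha\notin Y$. We use induction on $|Y|$. Let $Z\subset Y$ consist
of the non-neighbours of $\alpha$. Adding the elements of $Y\setminus Z$ one at
a time, the induction hypothesis gives
$\Prob(G_Y)\ge(1-\theta)^\Delta\Prob(G_Z)$. Hence
$\Prob(E_\alpha\cap G_Y)\le\Prob(E_\alpha\cap G_Z)\le\theta\Prob(G_Y)$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{tame}:}
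Choose the bonds $b_e$ independently and uniformly among those allowed. Given
the cut $b$, choose the family $(p_\alpha)$ with probability
$\rho(\prod_\alpha p_\alpha)$. Summing over the other projections, we see that
for any set $Y$ of large flags
\begin{equation}\label{marginal}
\Prob\big(b,(p_\gamma)_{\gamma\in Y}\big)
=\Prob(b)\,\rho\Big(\prod_{\gamma\in Y}p_\gamma\Big).
\end{equation}
Let $E_\alpha$ be the event $\ind(p_\alpha)>d^{240}$. By the edges of a flag
$(F,v)$ we mean the two edges of $\partial F$ at $v$. Two distinct large flags
are neighbours if they have a common edge. An edge belongs to at most four
flags, so a flag has at most six neighbours.

Fix a large flag $\alpha=(F,v)$. Let $s$ be the side of $F$ and let $e_1,e_2$
be the edges of $\alpha$, of lengths $\ell_1,\ell_2\in\{s/2,s\}$. Put
$u=\ell_1/2$ and $w=\ell_2/2$. For $0\le i\le u$ and $0\le j\le w$ let $J_{ij}$
be the arc consisting of $v$, the next $\ell_1/4-1+i$ sites of $e_1$ and the
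next $\ell_2/4-1+j$ sites of $e_2$. Choosing $b_{e_1}$ and $b_{e_2}$ amounts to
choosing $I_{Fv}=J_{ij}$ with $(i,j)$ uniform in $[u]\times[w]$. We have
$J_{ij}^-=J_{i-1,j-1}$, and $X:=J_{uw}$ satisfies
\begin{equation}\label{twelve}
|X|\Big(\frac1u+\frac1w\Big)\le\frac{3s}2\cdot\frac8s=12 .
\end{equation}

Let $Y$ contain neither $\alpha$ nor a neighbour of $\alpha$. The arcs of the
flags in $Y$, and hence their resolutions, depend only on
$b':=(b_e)_{e\ne e_1,e_2}$. Moreover each $p_\gamma$ with $\gamma\in Y$
commutes with the whole algebra $\M_F(X)$. If $\gamma$ belongs to another face,
this is Lemma \ref{commute}. If it belongs to $F$, its arc consists of a vertex
other than $v$ and of inner sites of edges other than $e_1,e_2$, so it is
disjoint from $X$.

Condition on values of $b'$ and $(p_\gamma)_{\gamma\in Y}$ which have positive
probability. Put $\pi:=\prod_{\gamma\in Y}p_\gamma$ and
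$\sigma:=\rho(\pi\,\cdot\,\pi)/\rho(\pi)$. This state does not depend on
$(i,j)$. By \eqref{marginal}, the conditional probability that $I_{Fv}=J_{ij}$
and $p_\alpha=p\in\R_F(J_{ij})$ is
$$
\frac1{uw}\,\frac{\rho(\pi p)}{\rho(\pi)}=\frac{\sigma(p)}{uw}.
$$
Apply Proposition \ref{typical} with $\M_{ij}=\M_F(J_{ij})$ and $t=240$. By
\eqref{twelve} the conditional probability of $E_\alpha$ is at most $1/20$. The
event $G_Y$ is determined by the values on which we conditioned, so
$$
\Prob(E_\alpha\cap G_Y)\le\tfrac1{20}\Prob(G_Y).
$$
Since $\frac1{20}<\frac17(\frac67)^6$, Lemma \ref{lll} applies with $\Delta=6$
and $\theta=\frac17$. There are at most $4|\Gamma^\circ|$ large flags and
$(\frac67)^4>\frac12$. So the pinning is tame with probability at least
$2^{-|\Gamma^\circ|}$.

It follows that for some cut the numbers $\rho(x)$, summed over the tame
pinnings with that cut, give at least $2^{-|\Gamma^\circ|}$. At most
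$d^{|\Gamma^\circ|}$ of these mutually orthogonal projections $x$ are nonzero,
and one of them has the required weight.
\hfill\rule{2mm}{2mm}

\subsection{Networks on all scales}

Let $\T$ be the tree of squares with root $\Lambda$ in which the children of a
square of side at least two are its faces. Its leaves are the plaquettes, its
depth is at most $m$, and it has at most $2n$ nodes. The sets
$\Gamma^\circ=\Gamma^\circ_Q$ of the inner nodes $Q$ partition $\Lambda^\circ$.

\begin{definition}\rm
({\em Consistent families})\\
Let a network be given on every inner node of $\T$, and put $V_\Box:=P_\Box$
for the leaves. The family is {\em consistent} if all its networks are thin and
$U_F=V_F$ for every node $F\ne\Lambda$. Here $U_F$ is taken from the network on
the parent of $F$.
\end{definition}

\begin{theorem}\label{family}
{\rm (Satisfiability and consistent families)}\\
i) A consistent family satisfies $V_Q\in\Sl(Q)$ for all $Q\in\T$. In particular
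$V_\Lambda\ne0$ implies $P\ne0$.\\
ii) If $P\ne0$, there is a consistent family with
$\tr_{\partial\Lambda}V_\Lambda\ge(2d)^{-n}$ in which every $\xi_v$ is a
projection, $|c_F(\beta)|\le d^n$, and every $y_{Fv}(j)$ is an MPO of bond
dimension $D$ along its arc, with entries of modulus at most one.
\end{theorem}
\begin{proof}
Part i) follows by induction from the leaves, using Proposition \ref{net}i),
Lemma \ref{glue} and \eqref{sat}.

For part ii) enumerate the inner nodes as $Q_1,Q_2,\dots$, and start with the
state $\rho_0:=\tr(P\,\cdot\,)/\tr P$. Given $\rho_{j-1}$, let $x_{Q_j}$ be the
projection of a tame pinning of $Q_j$ provided by Theorem \ref{tame} for this
state, and put
$$
\rho_j:=\rho_{j-1}(x_{Q_j}\,\cdot\,x_{Q_j})\,/\,\rho_{j-1}(x_{Q_j}).
$$
The $x_Q$ act on disjoint sets of sites, so
\begin{equation}\label{weight}
\rho_0\Big(\prod_Qx_Q\Big)=\prod_j\rho_{j-1}(x_{Q_j})\ge(2d)^{-n}.
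\end{equation}
Define $T_\Box:=P_\Box$ and $T_Q:=\tr_{\Gamma^\circ}(x_Q\prod_FT_F)$. By Lemma
\ref{glue} we have $T_Q=\tr_{Q^\circ}(X_QP_Q)\in\Sl(Q)$, where the projection
$X_Q$ is the product of the $x_{Q'}$ over the inner nodes $Q'\subset Q$. Thus
$\|T_Q\|_2\le d^n$. Since $\tr P\ge1$, \eqref{weight} gives
$\tr_{\partial\Lambda}T_\Lambda\ge(2d)^{-n}$.

Working upwards from the leaves, we construct on each inner node $Q$ a thin
network with $U_F=T_F$ for all faces $F$ and with $V_Q=T_Q$. At the time we
treat $Q$ we know that
\begin{equation}\label{rank}
\rk_J(T_F)\le D\quad\mbox{for every face $F$ and every arc }J\subset\partial F .
\end{equation}
For a plaquette this is trivial, and otherwise it follows from $T_F=V_F$ and
Proposition \ref{net}ii).

Take the cut and the projections $p_{Fv}$ of the pinning of $Q$. Put
$p_{Fv}:=\one$ for the flags which are not large, and
$\xi_v:=\prod_{F\ni v}p_{Fv}$. Then $\xi=x_Q$. For each flag let
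$$
\Sl_{Fv}:=\Sl_{I_{Fv}}(T_F),\qquad
\Sl^0_{Fv}:=\{y\in\Sl_{Fv}\mid p_{Fv}\,y\,p_{Fv}=0\}.
$$
By \eqref{rank} we have $\dim\Sl_{Fv}\le D$. The codimension of $\Sl^0_{Fv}$ in
$\Sl_{Fv}$ is at most $\chi$. For a large flag this follows from \eqref{small}
and tameness, and for the other flags from $\dim\B(I_{Fv})\le d^{62}$.

Let $y_{Fv}(1),\dots,y_{Fv}(D)$ list first an orthonormal basis of the
orthogonal complement of $\Sl^0_{Fv}$ in $\Sl_{Fv}$, then an orthonormal basis
of $\Sl^0_{Fv}$, and then zeros. Thus $y_{Fv}(j)\in\Sl^0_{Fv}$ for $j>\chi$. By
(S3) and \eqref{rank} each $y_{Fv}(j)$ has rank at most $D$ across every
initial interval of its arc, so it is an MPO of the required kind. By (S1) we
can expand $T_F$ in the products of these bases. This gives $U_F=T_F$ with
$|c_F(\beta)|\le\|T_F\|_2\le d^n$.

It remains to prove that the network is thin. Suppose $\beta_{Fv}>\chi$, and
write $p=p_{Fv}$ and $y_G=y_{Gv}(\beta_{Gv})$ for $G\ni v$. Then $py_Fp=0$. If
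$v\in\partial Q$, we have $p=\one$ and hence $K_v(\beta)=0$. Let
$v\notin\partial Q$. For $G\ne F$ the projection $p\in\M_F$ commutes with
$T_G\in\M_G$ by Lemma \ref{commute}. It lies in $\B(\Gamma_v)$, so it acts
trivially on $\partial G\setminus I_{Gv}$. By (S2) it commutes with $y_G$.
Using $\xi_v=p\,\xi_v\,p$ and cyclicity of the trace, we obtain
$$
K_v(\beta)=\tr_{\Gamma_v}\Big(\xi_v\,p\prod_{G\ni v}y_G\cdot p\Big)
=\tr_{\Gamma_v}\Big(\xi_v\prod_{G<F}y_G\cdot py_Fp\cdot\prod_{G>F}y_G\Big)=0 .
$$
So the network is thin, and Proposition \ref{net}i) gives $V_Q=T_Q$.
\end{proof}

\section{Certificates}

Theorem \ref{family} provides short descriptions of all the data except the
projections $\xi_v$. We remove this exception in Section 5.1 and draw the
conclusions in Section 5.2.

\subsection{The verifier}

Part i) of Theorem \ref{family} holds for arbitrary operators $\xi_v$, which
enter only through the at most $D^4$ numbers $K_v(\beta)$. We may therefore
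exchange $\xi_v$ for any operator giving the same numbers. By a {\em matrix
unit} we mean an operator $|s\rangle\langle t|$, where $s$ and $t$ belong to
the product basis.

\begin{lemma}\label{sparse}
Let $\Phi:\B(Y)\to\CC^r$ be linear and let $x\in\B(Y)$ be a projection. There
is a linear combination $\tilde x$ of at most $r$ matrix units, with
coefficients of modulus at most $d^{2|Y|}$, such that $\Phi(\tilde x)=\Phi(x)$.
\end{lemma}
\begin{proof}
Among the images of the matrix units choose a basis of the range of $\Phi$
whose determinant has maximal modulus. By Cramer's rule the image of every
matrix unit has coordinates of modulus at most one in this basis. The
projection $x$ has $d^{2|Y|}$ entries, each of modulus at most one.
\end{proof}

\begin{definition}\rm
({\em Certificates})\\
A certificate is a family of networks on the inner nodes of $\T$, in which
every $y_{Fv}(j)$ is given as an MPO of bond dimension $D$ along its arc, and
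every $\xi_v$ as a linear combination of at most $D^4$ matrix units. Its
{\em test quantities} are the $K_v(\beta)$, the numbers $\|U_F-V_F\|_2^2$, and
$\tr_{\partial\Lambda}V_\Lambda$.
\end{definition}
Since $n,d\le D$, a certificate consists of $D^{O(1)}$ complex numbers and
bits. The test quantities determine whether it is consistent.

\begin{proposition}\label{cert}
{\rm (Existence and evaluation of certificates)}\\
i) If $P\ne0$, there is a consistent certificate with
$\tr_{\partial\Lambda}V_\Lambda\ge(2d)^{-n}$ all of whose numbers have modulus
at most $d^{2n}$.\\
ii) The test quantities of any certificate can be computed with $D^{O(1)}$
ring operations and complex conjugations.
\end{proposition}
\begin{proof}
i) Take the family of Theorem \ref{family}ii). For each vertex
$v\notin\partial Q$ of each network apply Lemma \ref{sparse} to the map
$\xi_v\mapsto(K_v(\beta))_\beta$. This changes none of the $K_v$, $U_F$ and
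$V_Q$.

ii) For $v\in\partial Q$ the operator $K_v(\beta)$ is a product of at most two
$d\times d$ matrices. For $v\notin\partial Q$ it suffices to treat one of the
at most $D^4$ values of $\beta$ and one matrix unit in $\xi_v$. A matrix unit
is a tensor product of one-site operators, so the trace in \eqref{K} can be
taken site by site. This leaves a tensor network on the star $\Gamma_v$, which
is a tree of degree at most four. Each bond carries the indices of at most two
MPOs. We contract this tree from its leaves, meeting only arrays of size
$D^{O(1)}$.

Next we compute the $V_Q$ as MPOs by Proposition \ref{net}ii). This also gives
$\tr_{\partial\Lambda}V_\Lambda$. For a plaquette, $V_\Box$ is trivially an MPO
of bond dimension $d^8$. By \eqref{U}, $U_F-V_F$ is a linear combination of at
most $D^8+1$ operators, each in matrix product form of bond dimension $D$
around the cycle $\partial F$. The Hilbert--Schmidt product of two of them is
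the trace of a product of $|\partial F|$ transfer matrices of size at most
$D^2\times D^2$. This gives $\|U_F-V_F\|_2^2$.
\end{proof}

The verifier checks that the certificate is consistent and that
$\tr_{\partial\Lambda}V_\Lambda\ne0$. It never computes an arc algebra or a
minimal projection. These occur only in the proof that a certificate exists.

\subsection{The complexity of commuting Hamiltonians}

\begin{theorem}\label{main}
{\rm (Commuting plaquette systems are in $\NP$)}\\
There are a universal constant $c$ and a deterministic classical algorithm with
the following property. Given a commuting plaquette system of side $L$ and
local dimension $d$, with its matrix elements to $O(mn^2\log d)$ binary digits,
and given a bit string, the algorithm runs in time $L^{c\log d}$. It accepts
some bit string if and only if the system is satisfiable.

For every fixed $d\ge2$, satisfiability of commuting plaquette systems is
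$\NP$-complete.
\end{theorem}
\begin{proof}
In exact complex arithmetic the verifier of Section 5.1 is sound by Theorem
\ref{family}i). By Proposition \ref{cert} it is complete and uses
$D^{O(1)}=L^{O(\log d)}$ operations. Proposition \ref{round} of the Appendix
shows that the same holds with bit operations. This proves the first statement,
and membership in $\NP$ for fixed $d$. The problem is $\NP$-hard already for
$d=2$ [Sch]. For larger $d$, embed $\CC^2$ in $\CC^d$ and extend each $P_\Box$
by zero.
\end{proof}

The usual reductions [BV,Ha,IJ] carry this over to ground state energies.

\begin{corollary}
{\rm (Finite range Hamiltonians)}\\
Fix a local dimension and an interaction range. Let $H=\sum_Zh_Z$ be a sum of
commuting Hermitian terms of that range, with entries in $\mathbb Q(i)$, on a
rectangle, cylinder or torus of the square lattice. Given rationals $a<b$, the
problem of deciding whether the least eigenvalue of $H$ is at most $a$ or at
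least $b$ is in $\NP$.
\end{corollary}
\begin{proof}
Fold each periodic direction once and group the sites into blocks of bounded
size, so that every term acts within one plaquette. Assign each term to such a
plaquette, and add unconstrained sites to obtain a square whose side is a power
of two. The new local dimension is a constant.

The prover names an eigenvalue $\lambda_Z$ of each $h_Z$. The verifier computes
$\sum_Z\lambda_Z$ to within $(b-a)/4$ and checks that the result is below
$(a+b)/2$. Let $P_\Box$ be the product of the corresponding spectral
projections of the terms assigned to $\Box$. The eigenvalues and spectral
projections of matrices of bounded size over $\mathbb Q(i)$ can be computed to
polynomially many digits in polynomial time. The $P_\Box$ form a commuting
plaquette system, which is satisfiable iff $(\lambda_Z)$ is a joint eigenvalue
of the $h_Z$. Now apply Theorem \ref{main}.
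\end{proof}

Since Theorem \ref{main} is uniform in $d$, it also says something in dimension
$\nu\ge3$, where the transfer matrix method needs time $2^{O(L^{\nu-1})}$.

\begin{corollary}
{\rm (Higher dimensions)}\\
Fix $\nu\ge3$ and $d$. For commuting projections on the unit cubes of
$\{0,\dots,L\}^\nu$, the statement that their product is nonzero has a
classical certificate which can be checked in time $2^{O(L^{\nu-2}\log L)}$, up
to a factor polynomial in the input length.
\end{corollary}
\begin{proof}
Merge all sites which agree in the first two coordinates, and multiply the
projections lying over each plaquette. This gives a commuting plaquette system
of local dimension $d^{(L+1)^{\nu-2}}$.
\end{proof}

We close by noting what is not proved here. As in [Sch,IJ], the certificate
does not supply a circuit preparing a ground state. If $d$ may grow
polynomially with $n$, as it does in [Ha], Theorem \ref{main} gives
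nondeterministic time $n^{O(\log n)}$ and not $\NP$. Membership in $\NP$ for
three-dimensional lattices and for arbitrary interaction graphs is not settled
by our argument.

\appendix
\section{Appendix}

\subsection{Finite precision}

Here we replace the complex numbers of a certificate by dyadic rationals. The
matrices $V_\Box$ will be approximations to the $P_\Box$. Call the data
{\em bounded} if all numbers of the certificate and all entries of the $V_\Box$
have modulus at most $R:=2d^{2n}$.

\begin{lemma}\label{stable}
There is a universal integer $c_1\ge1$ such that, with $C:=d^{c_1n^2}$, the
following hold for bounded data.\\
i) Passing to other bounded data by changing every number by at most $\zeta$
changes each of $U_F$, $V_Q$, $K_v(\beta)$ and $\tr_{\partial\Lambda}V_\Lambda$
by at most $C\zeta$ in norm.\\
ii) If in the network on $Q$ we have $\|K_v(\beta)\|_2\le\zeta$ whenever an
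index exceeds $\chi$, then
$\|V_Q-\tr_{\Gamma^\circ}(\xi\prod_FU_F)\|_2\le C\zeta$.\\
iii) If $T_F\in\B(\partial F)$ satisfy $\|T_F\|_2\le\|U_F\|_2$ and
$\|T_F-U_F\|_2\le\zeta$ for all faces of $Q$, then
$\|\tr_{\Gamma^\circ}(\xi\prod_FT_F)-\tr_{\Gamma^\circ}(\xi\prod_FU_F)\|_2
\le C\zeta$.
\end{lemma}
\begin{proof}
A matrix element of $U_F$ is a sum of $D^{O(|\partial F|)}$ monomials of degree
$O(|\partial F|)$ in the data. A matrix element of $K_v(\beta)$ or of $\xi_v$
is a sum of $D^{O(|\Gamma_v|)}$ monomials of degree $O(|\Gamma_v|)$. In one
network we have $\sum_F|\partial F|\le4n$ and $\sum_v|\Gamma_v|\le n$, and
there are at most $4n$ flags. Hence every matrix element of a quantity in i) is
a sum of $D^{O(n)}$ monomials of degree $O(n)$. This gives i) with the constant
$(RD)^{O(n)}$.

By \eqref{full}, the difference in ii) is a sum of at most $D^{4n}$ terms. Each
has one factor of norm at most $\zeta$, and the norms of its other factors have
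product at most $(RD)^{O(n)}$.

For iii) exchange the factors one at a time. The numbers $\|\xi\|_2$ and
$\prod_F\max(1,\|U_F\|_2)$ are at most $(RD)^{O(n)}$. The partial trace and the
comparison of operator and Hilbert--Schmidt norms cost a factor $d^{O(n)}$.

Finally $RD\le d^{O(n)}$, so all three constants are at most $d^{O(n^2)}$.
\end{proof}

Let $\eta$ and $\zeta$ be the largest powers of two with
$$
\eta\le\tfrac14(2d)^{-n}d^{-n}(2C)^{-m},\qquad \zeta\le\eta/(2C).
$$
Then $\log(1/\zeta)=O(mn^2\log d)$. The {\em rounded verifier} takes for
$V_\Box$ a matrix over $\zeta\,\mathbb Z[i]$ whose entries are within $\zeta$
of those of $P_\Box$. It expects a bounded certificate over
$\zeta\,\mathbb Z[i]$, and it accepts iff
\begin{align}
\|K_v(\beta)\|_2&\le\eta\quad\mbox{whenever an index exceeds }\chi,\label{t1}\\
\|U_F-V_F\|_2&\le\eta\quad\mbox{for all }F\in\T,\ F\ne\Lambda,\label{t2}\\
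|\tr_{\partial\Lambda}V_\Lambda|&\ge\tfrac12(2d)^{-n}.\label{t3}
\end{align}

\begin{proposition}\label{round}
{\rm (The rounded verifier)}\\
The rounded verifier uses $D^{O(1)}$ bit operations, and it accepts some
certificate if and only if $P\ne0$.
\end{proposition}
\begin{proof}
Carry out the computation of Proposition \ref{cert}ii) exactly. Every
intermediate result is a signed sum of $D^{O(n)}$ monomials of degree $O(n)$ in
the data and their conjugates. It therefore has $(n\log d)^{O(1)}$ digits,
which proves the time bound.

Let $P\ne0$. Round each number in the certificate of Proposition \ref{cert}i)
to $\zeta\,\mathbb Z[i]$. The result is bounded. By Lemma \ref{stable}i) the
left hand sides of \eqref{t1}--\eqref{t3} change by at most $2C\zeta\le\eta$,
so the rounded certificate is accepted.

Conversely, let a certificate be accepted, and let $\epsilon_Q$ be the distance
of $V_Q$ from the subspace $\Sl(Q)$. For a plaquette
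$\epsilon_\Box\le d^4\zeta\le\eta$. For a face $F$ of an inner node $Q$, let
$T_F$ be the orthogonal projection of $U_F$ onto $\Sl(F)$. Then
$\|T_F\|_2\le\|U_F\|_2$, and $\|T_F-U_F\|_2\le\eta+\epsilon_F$ by \eqref{t2}.
By Lemma \ref{glue} we have $\tr_{\Gamma^\circ}(\xi\prod_FT_F)\in\Sl(Q)$. Hence
\eqref{t1} and Lemma \ref{stable}ii), iii) give
$$
\epsilon_Q\le C\eta+C\big(\eta+\max_F\epsilon_F\big).
$$
Induction on the height $j$ of $Q$ in $\T$ yields
$\epsilon_Q+2\eta\le3(C+1)^j\eta$. Since $C\ge2^9$, we have
$3(C+1)^m<2(2C)^m$, and so $\epsilon_\Lambda<2(2C)^m\eta$. If $P=0$, then
$\Sl(\Lambda)=0$ and
$$
|\tr_{\partial\Lambda}V_\Lambda|\le d^n\|V_\Lambda\|_2=d^n\epsilon_\Lambda
<\tfrac12(2d)^{-n},
$$
contrary to \eqref{t3}. Therefore $P\ne0$.
\end{proof}

\begin{thebibliography}{NSW}

\bibitem[AE]{AE} D. Aharonov, L. Eldar, {\em On the complexity of commuting
local Hamiltonians, and tight conditions for topological order in such
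systems}, arXiv:1102.0770.

\bibitem[AKV]{AKV} D. Aharonov, O. Kenneth, I. Vigdorovich, {\em On the
complexity of two dimensional commuting local Hamiltonians}, arXiv:1803.02213.

\bibitem[BH]{BH} J. Bostanci, Y. Hwang, {\em Commuting local Hamiltonians
beyond 2D}, arXiv:2410.10495.

\bibitem[BV]{BV} S. Bravyi, M. Vyalyi, {\em Commutative version of the local
Hamiltonian problem and common eigenspace problem}, Quantum Inf. Comput.
{\bf 5} (2005), 187--215.

\bibitem[ES]{ES} P. Erd\H{o}s, J. Spencer, {\em Lopsided Lov\'asz local lemma
and Latin transversals}, Discrete Appl. Math. {\bf 30} (1991), 151--154.

\bibitem[Ha]{Ha} M. B. Hastings, {\em Matrix product operators and central
elements: classical description of a quantum state}, arXiv:1207.1671.

\bibitem[IJ]{IJ} S. Irani, J. Jiang, {\em Commuting local Hamiltonian problem
on 2D beyond qubits}, arXiv:2309.04910.

\bibitem[Ki]{Ki} A. Kitaev, {\em Fault-tolerant quantum computation by anyons},
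Ann. Phys. {\bf 303} (2003), 2--30.

\bibitem[LW]{LW} M. Levin, X.-G. Wen, {\em String-net condensation: a physical
mechanism for topological phases}, Phys. Rev. B {\bf 71} (2005), 045110.

\bibitem[MS]{MS} I. Markov, Y. Shi, {\em Simulating quantum computation by
contracting tensor networks}, SIAM J. Comput. {\bf 38} (2008), 963--981.

\bibitem[NSW]{NSW} F. Nill, K. Szlach\'anyi, H.-W. Wiesbrock, {\em Weak Hopf
algebras and reducible Jones inclusions of depth 2. I: From crossed products to
Jones towers}, arXiv:math/9806130.

\bibitem[Sch]{Sch} N. Schuch, {\em Complexity of commuting Hamiltonians on a
square lattice of qubits}, arXiv:1105.2843.

\bibitem[SZ]{SZ} I. Shalit, M. Zhandry, {\em The commuting local Hamiltonian
problem: relativized evidence against BQP-hardness}, arXiv:2609.38957.

\bibitem[V1]{V1} G. Vidal, {\em Efficient classical simulation of slightly
entangled quantum computations}, Phys. Rev. Lett. {\bf 91} (2003), 147902.

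\bibitem[V2]{V2} G. Vidal, {\em Entanglement renormalization}, Phys. Rev. Lett.
{\bf 99} (2007), 220405.

\bibitem[Wh]{Wh} H. Whitney, {\em Analytic extensions of differentiable
functions defined in closed sets}, Trans. Amer. Math. Soc. {\bf 36} (1934),
63--89.

\end{thebibliography}

\end{document}
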